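\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dx}{\,\mathrm{d}^{\times}}

\title[Restriction for highly degenerate quadratic surfaces]{Sharp restriction estimates for all highly degenerate quadratic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gan, Guth and Oh conjectured that an extension estimate for a quadratic surface is true as soon as it is true for bump functions adapted to rectangles. Let the surface be arbitrary, of codimension $n$ and of any dimension. We prove the $L^q\to L^q$ case of this conjecture for $q>2+4\sqrt n$. We prove the $L^p\to L^q$ case, up to the boundary, for $\min\{q,2q/p'\}>2+5\sqrt n$. This determines the whole range of exponents, up to its boundary, for every quadratic surface whose integrability exponent exceeds $2+5\sqrt n$. The proof confines the degeneracy to $O(\sqrt n)$ variables and carries out an affine invariant broad--narrow analysis in them. The resulting integral over all ellipsoids is estimated without loss.
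\end{abstract}

\maketitle

\section{Introduction}

Let $\Q=(Q_1,\dots,Q_n)$ be a linearly independent tuple of real quadratic forms on $\R^d$, and set
$$E^{\Q}f(x,y):=\int_{[0,1]^d}e^{2\pi i(x\cdot\xi+y\cdot\Q(\xi))}f(\xi)\dd\xi,\qquad (x,y)\in\R^d\times\R^n.$$
The restriction problem for the graph of $\Q$ asks for which $p$ and $q$ one has
\begin{equation}\label{aim}
\|E^{\Q}f\|_{L^q(\R^{d+n})}\lesssim\|f\|_{L^p([0,1]^d)}.
\end{equation}

For the elliptic paraboloid, the conjectured open range now follows from the proof of the local smoothing conjecture by OpenAI; see \cite{Wang}. In higher codimension, sharp results have been obtained for particular classes. Christ \cite{Chr82,Chr85} and Mockenhaupt \cite{Moc} treated nondegenerate surfaces for $p=2$, and the case $d=n=2$. The surface of maximal codimension was settled in \cite{Moc,BL,Obe}. Surfaces with $(d,n)=(3,2)$ were studied by Guo--Oh \cite{GO} and recently by Duncan--Vargas \cite{DV}. Cao--Miao--Pang \cite{CMP}, whose paper is our starting point, found the sharp range for monomial tuples with a nonzero generalized Jacobian and a repeated variable, and for certain perturbations of them. Estimates valid for general $\Q$, but usually not sharp, are given in \cite{GOZZ,GGO}; see also \cite{CLMP} for weighted estimates.

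Gan--Guth--Oh \cite[Section 1.4]{GGO} proposed a general answer in two conjectures. The first says that \eqref{aim} holds with $p=q$ if it holds for a bump function adapted to $[0,1]^d$. The second says that \eqref{aim} holds if it holds for bump functions adapted to arbitrary rectangles.

Both tests can be made explicit. Let $W$ be the $n$-dimensional space of the Hessian matrices of the forms $y\cdot\Q$. For a real symmetric matrix $Y$ put $D(Y):=|\det(I+iY)|$, and define the \emph{integrability exponent}
$$q_{\Q}:=\inf\Big\{q:\int_W D(Y)^{1-q/2}\dd Y<\infty\Big\}.$$
We check in Section \ref{s2} that the first test is equivalent to $q>q_\Q$, and that the second is equivalent to
\begin{equation}\label{test}
\int_W D(A^TYA)^{1-q/2}\dd Y\lesssim|\det A|^{1-q/p'}\qquad\text{for all }A\in GL_d(\R),\ \|A\|\le1.
\end{equation}
In particular, \eqref{test} is necessary for \eqref{aim}.

\begin{theorem}\label{main}
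Let $\Q$ be any linearly independent $n$-tuple of quadratic forms on $\R^d$. Let $1<p\le\infty$ and $2\le q<\infty$.

\noindent{\rm(1)} Suppose that $q>2+4\sqrt n$. Then \eqref{aim} holds with $p=q$ if and only if $q>q_\Q$.

\noindent{\rm(2)} Suppose that $\min\{q,2q/p'\}>2+5\sqrt n$. If \eqref{test} holds, then \eqref{aim} holds for $(p,\tilde q)$ for every $\tilde q>q$.

\noindent{\rm(3)} Suppose that $q_\Q>2+5\sqrt n$. Then the implication in {\rm(2)} is true for all $p$ and $q$. Thus \eqref{test} gives the entire range of \eqref{aim}, up to its boundary.
\end{theorem}

\begin{remark}
The thresholds do not depend on $d$, and nothing is assumed about the shape of the forms. The exponent $q_\Q$ can be as large as $n+3$, as for $\Q=(\xi_1^2,\xi_1\xi_2,\dots,\xi_1\xi_n)$. By \eqref{tau} below, part (3) applies whenever more than $5a\sqrt n$ independent forms in the span of $\Q$ vanish on a common subspace of codimension $a\ge 1$. For even $q$ and $p=\infty$, testing on a bump is an easy consequence of Plancherel's theorem, but this locates the critical exponent only to within $2$.

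Theorem \ref{struct} is a more flexible version of Theorem \ref{main}. It gives, for example, the range $q>n+2$ for $(\xi_1^2,\xi_1\xi_2,\dots,\xi_1\xi_{n-1},\xi_1\xi_n+\xi_2^2)$ with $n\ge4$, which was left open at the end of \cite{CMP}. We do not settle the general problem below the stated thresholds.
\end{remark}

Let us explain the proof. As observed in \cite{GO,CMP}, the narrow case of the Bourgain--Guth analysis \cite{BG} calls for anisotropic rescaling, and this changes the surface. For monomial tuples one can work with boxes parallel to the axes. A general surface forces us to consider boxes of every orientation. In $d$ variables there are too many of them, and a sum over all of them gives the wrong exponent.

We therefore first choose a subspace $N$, of codimension $a\lesssim\sqrt n$, on which the forms that do not vanish identically give enough decay for a $TT^*$ estimate. No decomposition is needed in the directions of $N$. In the other $a$ variables we replace the iteration by the choice of one extremal convex body. Its contribution is controlled by $a+1$ affinely independent pieces. Their product is estimated by Plancherel's theorem, in the tradition of \cite{Fef,Zyg,Chr85,BL,Obe} and of the bilinear estimates in \cite{GO,CMP}.

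This bounds $\|E^\Q f\|_q^q$ by an integral over the ellipsoids of $\R^a$, and two further results show that nothing has been lost. Lemma \ref{compare} bounds the total weight of these ellipsoids by the norm of the extension of a single bump. Proposition \ref{embed}, needed when $p<q$, shows that such a weight can be tested on convex sets. Its proof uses Guth's visibility theorem \cite{Guth} and the wedge product estimates of Zhang \cite{Zhang}; see also \cite{ZK}. Gressman \cite{Gre} used the latter circle of ideas to obtain testing conditions for Radon-like operators.

\medskip
\noindent\textbf{Outline of the paper.} Section \ref{s2} concerns the function $D$ and the choice of $N$. Section \ref{s3} contains the broad--narrow analysis, the multilinear estimate and the embedding theorem. Theorem \ref{main} is proved in Section \ref{s4}, and examples are computed in Section \ref{s5}.

\medskip
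\noindent\textbf{Notation.} We write $e(t)=e^{2\pi it}$. The closed unit ball is $\B$, and $\|\cdot\|$ is the operator norm of a matrix. Implicit constants may depend on $\Q$, $N$ and the exponents. A space of matrices carries Lebesgue measure, which is the unit mass if the space is zero. The Haar measure on $GL_a(\R)$ is $\dx A=|\det A|^{-a}\dd A$, and we often use that
\begin{equation}\label{haar}
\int_{\|A\|\le1}|\det A|^{\beta}\dx A<\infty\qquad\text{for }\beta>a-1.
\end{equation}
We put $U:=\{G\in GL_a(\R):\|G\|\le1,\ \|G^{-1}\|\le2\}$.

\section{Properties of the determinant function}\label{s2}

For compactly supported $f$ and any symmetric matrix $Y$, write
$$Ef(x,Y):=\int e\big(x\cdot\xi+\tfrac12\xi^TY\xi\big)f(\xi)\dd\xi .$$
Then $E^\Q f$ is the restriction of $Ef$ to $\R^d\times W$, and $\|Ef\|_q$ will denote the norm on this space. Since $\|(I+iY)^{-1}\|\le1$,
\begin{equation}\label{const}
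D(Y+Y_1)\le(1+\|Y_1\|)^dD(Y).
\end{equation}

\begin{lemma}\label{bump}
Let $0\ne\psi\in C_c^\infty(\R^d)$ and $2\le q<\infty$. For all symmetric $Y$,
$$\|E\psi(\cdot,Y)\|_{L^\infty(\R^d)}\lesssim D(Y)^{-1/2},\qquad\|E\psi(\cdot,Y)\|_{L^q(\R^d)}^q\sim D(Y)^{1-q/2}.$$
\end{lemma}

\begin{proof}
The first bound holds for $e^{-\pi|\xi|^2}$ by the Gaussian integral. By Fourier inversion, $\psi$ is an absolutely convergent superposition of modulations of this Gaussian, so the bound holds for $\psi$. Plancherel's theorem now gives the upper bound in $L^q$.

Integration by parts gives $xE\psi=-E(Y\xi\psi)-(2\pi i)^{-1}E(\nabla\psi)$. Hence $(I+Y^2)^{-1/2}x\,E\psi$ is bounded in $L^2(\R^d)$. So half of the $L^2$ mass of $E\psi(\cdot,Y)$ lies in an ellipsoid of volume $O(D(Y))$, and H\"older's inequality gives the lower bound.
\end{proof}

If $f(\xi)=\psi(A^{-1}(\xi-c))$, the lemma and a change of variables give
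$$\|Ef\|_q^q\sim|\det A|^{q-1}\int_WD(A^TYA)^{1-q/2}\dd Y.$$
This identifies \eqref{test} with the test on rectangles. Moreover, $D^2$ is a polynomial that tends to infinity on $W$. By \cite{CLR}, the volume of $\{Y\in W:D(Y)\le\lambda\}$ is comparable to $\lambda^\alpha(\log\lambda)^m$ for large $\lambda$, with $\alpha$ rational and $m\ge0$ an integer. Hence $\int_WD^{1-q/2}$ converges exactly when $q>q_\Q$.

For a subspace $N\subset\R^d$, let $W|_N$ be the space of restrictions to $N$ of the quadratic forms in $W$. Let $W_N\subset W$ be the kernel of this restriction. When $W\neq0$, define
$$\tau(W):=\max_{N\ne\R^d}\frac{\dim W_N}{\operatorname{codim}N}.$$

\begin{lemma}\label{slope}
For any nonzero space $W$ of symmetric matrices and any $s>\tau(W)$, we have $\int_WD^{-s}<\infty$.
\end{lemma}

\begin{proof}
Write $\tau=\tau(W)$ and $n=\dim W$. Fix $0<\epsilon<1$, let $\varphi(t)=(1+t^2)^{(1+\epsilon)/2}$, and let $\Phi(Y)=\operatorname{tr}\varphi(Y)$ for $Y\in W$. Order the eigenvalues $\lambda_i$ of $Y$ so that $m_i=(1+\lambda_i^2)^{1/2}$ is nonincreasing, and put $m_{d+1}=1$. Since $\varphi''(t)\ge\epsilon(1+t^2)^{-1/2}$, the Hessian of $\Phi$ at $Y$, written in an eigenbasis of $Y$, satisfies
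$$\nabla^2\Phi(Z,Z)=\sum_{i,l}\frac{\varphi'(\lambda_i)-\varphi'(\lambda_l)}{\lambda_i-\lambda_l}Z_{il}^2\gtrsim_\epsilon\frac{\|Z|_{N_j}\|^2}{m_{j+1}}\qquad(0\le j<d).$$
Here $N_j$ is spanned by the last $d-j$ eigenvectors, and the quotient means $\varphi''(\lambda_i)$ if $\lambda_i=\lambda_l$.

For every $N$ of codimension $j$, the map $Z\mapsto Z|_N$ on $W$ has a kernel of dimension at most $\tau j$. By compactness of the Grassmannian, its $l$th smallest singular value is bounded below whenever $l>\tau j$. Take $j=\lceil l/\tau\rceil-1$, which is less than $d$ because $n\le\tau d$. We find that the $l$th smallest eigenvalue of $\nabla^2\Phi$ is $\gtrsim_\epsilon1/m_{\lceil l/\tau\rceil}$. Therefore
$$\det\nabla^2\Phi(Y)\gtrsim_\epsilon\prod_{l=1}^nm_{\lceil l/\tau\rceil}^{-1}\ge\prod_{j=1}^d\Big(\frac{m_{j+1}}{m_j}\Big)^{\tau j}=D(Y)^{-\tau}.$$
The gradient of the strictly convex function $\Phi$ is injective, and it maps $\{\|Y\|\le R\}$ into a ball of radius $O(R^\epsilon)$ for $R\geq 1$. Thus $\int_{\|Y\|\le R}D^{-\tau}\lesssim_\epsilon R^{\epsilon n}$. As $D(Y)\ge\max\{1,\|Y\|\}$, we conclude by taking $\epsilon n<s-\tau$ and summing over dyadic $R$.
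\end{proof}

If $N$ has codimension $a$, the elements of $W_N$ have rank at most $2a$. So $D(Z)\lesssim(1+\|Z\|)^{2a}$ on $W_N$. Together with \eqref{const} and Lemma \ref{slope}, this gives
\begin{equation}\label{tau}
2+\tau(W)\le q_\Q\le2+2\tau(W).
\end{equation}

\begin{definition}
A subspace $N$ of codimension $a$ is \emph{$q$-admissible} if either $W|_N=0$ and $q>2a+2$, or
$$q\ge2a+4\quad\text{and}\quad\int_{W|_N}D(Y)^{-(q-2a-2)/4}\dd Y<\infty.$$
\end{definition}

Admissibility is preserved when $q$ increases. The next choice is modelled on that of a maximal destabilizing subspace.

\begin{lemma}\label{choice}
If $q>2+4\sqrt n$, there is a $q$-admissible subspace. If $q>2+5\sqrt n$, it can be chosen with $4a<q$.
\end{lemma}

\begin{proof}
Put $s=q/2-1$, so that $s^2>4n$, and let
$$k(a)=\frac12\int_0^a(s-t)_+\dd t=\frac{s^2-(s-a)_+^2}{4}.$$
Choose $N$ to maximize $\dim W_N-k(\operatorname{codim}N)$, and let $a$ be its codimension. Comparison with $\R^d$ gives $k(a)\le\dim W_N$, that is,
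\begin{equation}\label{abound}
s-a\ge\sqrt{s^2-4\dim W_N}\ge\sqrt{s^2-4n}>0.
\end{equation}
So $N$ is admissible if $W|_N=0$. Otherwise $\dim W_N\le n-1$, and \eqref{abound} gives $s-a>2$. If $N'\subset N$ has codimension $b\ge1$ in $N$, maximality gives
$$\dim W_{N'}-\dim W_N\le k(a+b)-k(a)<b(s-a)/2.$$
Thus $\tau(W|_N)<(s-a)/2=(q-2a-2)/4$, and Lemma \ref{slope} shows that $N$ is admissible. Finally, if $s>\frac52\sqrt n$, then \eqref{abound} gives $a<\frac25s<q/4$.
\end{proof}

From now on we fix $N$ and rotate so that $\xi=(u,\eta)\in\R^a\times\R^{d-a}$ and $N=\{u=0\}$. Until Section \ref{s4} we assume that $a\ge1$. An element of $W_N$ has the form
$$Z=\begin{pmatrix}Z_1&Z_2\\Z_2^T&0\end{pmatrix}.$$
Put $H=(I+Z_2Z_2^T)^{1/2}$ and $S=H^{-1}Z_1H^{-1}$. Taking a Schur complement, we get
\begin{equation}\label{schur}
D(Z)=|\det(I+Z_2Z_2^T+iZ_1)|=(\det H)^2D(S).
\end{equation}
For $A\in GL_a(\R)$, let $\tilde A=A\oplus I\in GL_d(\R)$ and define
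$$\PP(A):=\{Z\in W_N:\|A^TZ_1A\|\le1,\ \|A^TZ_2\|\le1\},\qquad\dd\mu_q(A):=|\det A|^{q-2}|\PP(A)|\dx A.$$
The measure $\mu_q$ adds up the contributions of the Knapp examples of all shapes $A\B\times\B$. The sets $\PP(A)$ may overlap heavily. Nevertheless, the sum is controlled by a single bump.

\begin{lemma}\label{compare}
If $q>2a+2$, then for every $A_0\in GL_a(\R)$,
$$\mu_q\{A:A\B\subset A_0\B\}\lesssim|\det A_0|^{q-2}\int_{W_N}D(\tilde A_0^TZ\tilde A_0)^{1-q/2}\dd Z.$$
\end{lemma}

\begin{proof}
The constant will depend only on $d$ and $q$. We may therefore replace $W_N$ by $\tilde A_0^TW_N\tilde A_0$, with the transported measure, and assume that $A_0=I$. Let $W_R=\{Z\in W_N:\|Z\|\le R\}$ and
$$J=\int_{\|A\|\le1}|\det A|^{q-2}\,|\PP(A)\cap W_R|\dx A.$$
This is finite by \eqref{haar}. It suffices to bound it uniformly in $R$.

If $\|A\|\le1$ and $Z\in\PP(A)$, then $G=HA$ satisfies $\|G\|\le2$ and $\|G^TSG\|\le1$. Hence
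\begin{equation}\label{J}
J\le\int_{\|G\|\le2}|\det G|^{q-2}\int_{W_R}(\det H)^{2-q}\,\mathbf 1_{\{\|G^TSG\|\le1\}}\dd Z\dx G.
\end{equation}
Let $T$ be large. Where $\|G^{-1}\|\le T$, the indicator forces $\|S\|\le T^2$. By \eqref{schur} and \eqref{haar}, this part of \eqref{J} is at most $C_T\int_{W_N}D^{1-q/2}$.

Let $J'$ be the remaining part. For $G_1\in U$, substitute $G=G_1G_2$. Then $G_2$ lies in $\Gamma=\{\|G_2\|\le4,\ \|G_2^{-1}\|>T/2\}$. Average over $G_1\in U$, and for fixed $Z$ substitute $A=H^{-1}G_1$. This matrix satisfies $\|A\|\le1$ and $\|A^TZ_2\|\le1$, so
$$J'\lesssim\int_\Gamma|\det G_2|^{q-2}\int_{\|A\|\le1}|\det A|^{q-2}\,|X(A,G_2)|\dx A\dx G_2,$$
where
$$X(A,G_2)=\{Z\in W_R:\|A^TZ_2\|\le1,\ \|G_2^T(A^TZ_1A)G_2\|\le1\}.$$
The symmetric $a\times a$ matrices $S'$ with $\|G_2^TS'G_2\|\le1$ form a convex set. It has volume $O(|\det G_2|^{-a-1})$ and contains a ball of radius $1/16$, so it is covered by $O(|\det G_2|^{-a-1})$ unit balls. Split $X(A,G_2)$ according to the ball that contains $A^TZ_1A$. Two points of the same piece differ by an element of $2(\PP(A)\cap W_R)$. Therefore
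$$|X(A,G_2)|\lesssim|\det G_2|^{-a-1}|\PP(A)\cap W_R|,\qquad J'\le CJ\int_\Gamma|\det G_2|^{q-a-3}\dx G_2 .$$
Since $q-a-3>a-1$, the last integral tends to zero as $T\to\infty$. We choose $T$ so that $J'\le J/2$ and absorb this term.
\end{proof}

\section{Broad--narrow analysis on ellipsoids}\label{s3}

An affine map of $\R^a$ is written $g(u)=c+Au$. The measure $\dd g=|\det A|^{-1}\dd c\dx A$ is invariant under left multiplication. The average of a function $F$ over $g(2\B)$ is denoted by $\langle F\rangle_g$, so that $\int\langle F\rangle_g\dd c=\int F$.

Let $e_0=0$, let $e_1,\dots,e_a$ be the standard basis, and put $\rho=1/(10a)$. Any points $u_j\in e_j+\rho\B$, $0\le j\le a$, are affinely independent.

\subsection{The pointwise inequality}
Fix a smooth function $0\le\psi\le1$ supported in $\rho\B$ and equal to $1$ on $\frac\rho2\B$. Define
$$\psi_{j,\nu}(u)=\psi(u-e_j)e(\nu\cdot u),\qquad M_jh(g)=\sum_{\nu\in\mathbb Z^a}(1+|\nu|)^{-a-1}\Big|\int h\cdot(\psi_{j,\nu}\circ g^{-1})\Big|.$$

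\begin{lemma}\label{broad}
There is $L=L(a)$ such that, for $0<\epsilon<1$ and every bounded function $h$ supported in $\B\subset\R^a$,
$$\Big|\int h\Big|^q\lesssim_\epsilon\int_{\|A\|\le L}|\det A|^{-\epsilon q}\prod_{j=0}^aM_jh(g)^{\frac q{a+1}}\dd g.$$
\end{lemma}

\begin{proof}
Say that a smooth function $\phi$ is adapted to a convex body $B$ if it is supported in $B$ and $|\partial_{v_1}\cdots\partial_{v_m}\phi|\le1$ for all $0\le m\le a+1$ and all $v_i\in B-B$. Let $\|h\|_B$ be the supremum of $|\int\phi h|$ over such $\phi$, and let
$$\Lambda=\sup_{B\subset2\B}|B|^{-\epsilon}\|h\|_B.$$
Then $|\int h|\lesssim\Lambda<\infty$, and we may assume that $\Lambda>0$. Choose $B\subset 2\B$ with $|B|^{-\epsilon}\|h\|_B\ge\Lambda/2$, and an adapted $\phi$ with $|\int\phi h|\ge\|h\|_B/2$. By John's theorem, we may measure distances in affine coordinates in which $\B\subset B\subset a\B$.

Let $1\ll K\ll K_1$ be constants. Take a smooth partition of unity $\{\chi_\theta\}$ on $a\B$, subordinate to $O(K_1^a)$ balls $\theta$ of radius $1/K_1$. Call $\theta$ \emph{significant} if $\|h\|_\theta\ge c_0K_1^{-a}\|h\|_B$, where $c_0=c_0(a)$ is small.

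Suppose that the centers of all significant balls are within $1/K$ of a hyperplane. Let $\chi$ be a standard cutoff in the normal variable, equal to $1$ within $2/K$ of the hyperplane and supported within $3/K$ of it. The function $\phi(1-\chi)\chi_\theta$ is a bounded multiple of a function adapted to $\theta$, and it vanishes if $\theta$ is significant. Hence $|\int\phi(1-\chi)h|\le\|h\|_B/4$, and so $|\int\phi\chi h|\ge\|h\|_B/4$.

Let $B'$ be the part of $B$ within $3/K$ of the hyperplane. Then $\phi\chi$ is a multiple, bounded independently of $K$, of a function adapted to $B'$. Also $|B'|\lesssim|B|/K$. It follows that $|B'|^{-\epsilon}\|h\|_{B'}\gtrsim K^\epsilon\Lambda$. This is impossible once $K=K(a,\epsilon)$ is large.

We can therefore choose significant balls $\theta_0,\dots,\theta_a$ in turn, each with its center more than $1/K$ away from the affine span of the earlier centers. Let $g_0$ be the affine map taking $e_j$ to the center of $\theta_j$. In the present coordinates, its linear part has norm $O(1)$ and its inverse has norm $O(K^a)$. If $K_1\gg K^a$, there is a fixed neighborhood $\mathcal U$ of the identity such that $g^{-1}\theta_j\subset e_j+\frac\rho2\B$ for all $g\in g_0\mathcal U$ and all $j$.

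If $\phi_j$ is adapted to $\theta_j$, then $\phi_j\circ g$ has bounded $C^{a+1}$ norm. Expanding it in a Fourier series on the unit cube centered at $e_j$ gives $\|h\|_{\theta_j}\lesssim M_jh(g)$. In the original coordinates, every $g\in g_0\mathcal U$ has $\|A\|\le L$ and $|\det A|\sim_\epsilon|B|$. Thus
$$\Big|\int h\Big|\lesssim|B|^{-\epsilon}\|h\|_B\lesssim_\epsilon|\det A|^{-\epsilon}\min_jM_jh(g)\qquad(g\in g_0\mathcal U).$$
We raise this to the power $q$ and integrate over $g_0\mathcal U$, whose measure does not depend on $g_0$.
\end{proof}

\subsection{A uniform multilinear estimate}

\begin{lemma}\label{multi}
Let $N$ be $q$-admissible and put $\sigma=q-2a-2$. Suppose that $f_j$ is supported in $g(e_j+\rho\B)\times\B$ and that $\|f_j(u,\cdot)\|_2\le F(u)$, for $0\le j\le a$. Then, uniformly in $g$,
$$\int_{\R^d\times W}\prod_{j=0}^a|Ef_j|^{\frac q{a+1}}\lesssim|\det A|^{q-1}|\PP(A)|\,\langle F^2\rangle_g^{a+1}\langle F\rangle_g^{\sigma}.$$
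\end{lemma}

\begin{proof}
Put $\tilde f_j(u,\eta)=f_j(g(u),\eta)$. After an affine change of $x$, the left side equals
\begin{equation}\label{rescaled}
|\det A|^{q-1}\int_{\R^d\times W}\prod_j|E\tilde f_j(x,\tilde A^TY\tilde A)|^{\frac q{a+1}}\dd x\dd Y.
\end{equation}
Write $W=W_N\oplus W'$ and $Y=Z+Y'$. Restriction to $N$ identifies $W'$ with $W|_N$. We claim that for each $Y'$,
\begin{equation}\label{L2}
\int_{\R^d\times W_N}\prod_j|E\tilde f_j(x,\tilde A^T(Z+Y')\tilde A)|^2\dd x\dd Z\lesssim|\PP(A)|\prod_j\|\tilde f_j\|_2^2.
\end{equation}
The phase containing $Y'$ can be absorbed into $\tilde f_j$, so let $Y'=0$.

Let $V$ be the space of all symmetric matrices whose form vanishes on $N$, and consider $\Pi=\prod_jE\tilde f_j$ on $\R^d\times V$. It is the Fourier transform of the image of the measure $\prod_j\tilde f_j(\xi_j)\dd\xi_j$ under the map that sends $(\xi_0,\dots,\xi_a)$ to the functional $(x,Z)\mapsto\sum_j(x\cdot\xi_j+\frac12\xi_j^TZ\xi_j)$.

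This map is a submersion wherever $u_0,\dots,u_a$ are affinely independent. Indeed, suppose that $x+Z\xi_j=0$ for all $j$, and write $x=(x',x'')$. The equations $x''+Z_2^Tu_j=0$ give $x''=0$ and $Z_2=0$. The equations $x'+Z_1u_j=0$ then give $x'=0$ and $Z_1=0$. So the image of Lebesgue measure on $\prod_j((e_j+\rho\B)\times\B)$ has bounded density. The Cauchy--Schwarz inequality and Plancherel's theorem give $\|\Pi\|_{L^2(\R^d\times V)}\lesssim\prod_j\|\tilde f_j\|_2$.

The function $\Pi(x,\cdot)$ has Fourier support in a fixed bounded set. Hence $|\Pi|^2\le|\Pi|^2*w$ for a rapidly decreasing function $w$ on $V$. Under the map $Z\mapsto\tilde A^TZ\tilde A$ from $W_N$ to $V$, the preimage of any unit ball lies in a translate of $2\PP(A)$. Thus $\int_{W_N}w(\tilde A^TZ\tilde A-Z')\dd Z\lesssim|\PP(A)|$ uniformly in $Z'\in V$, and \eqref{L2} follows.

Next, $|E\tilde f_j(x,\tilde A^T(Z+Y')\tilde A)|$ is at most
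$$R_j(Y'):=\int\sup_{x''}\Big|\int e\big(x''\cdot\eta+\tfrac12\eta^T(Y'|_N)\eta\big)\tilde f_j(u,\eta)\dd\eta\Big|\dd u,$$
because the rest of the phase is affine in $\eta$. We claim that
\begin{equation}\label{str}
\|R_j\|_{L^\sigma(W')}\lesssim\int\|\tilde f_j(u,\cdot)\|_2\dd u\lesssim\langle F\rangle_g.
\end{equation}
If $W'=0$, this is the Cauchy--Schwarz inequality. Otherwise $\sigma\ge2$. Let $\mathcal T$ be the extension operator of $W|_N$, with a smooth cutoff equal to $1$ on $\B$. By Lemma \ref{bump}, the convolution kernel of $\mathcal{TT}^*$ is $O(D^{-1/2})$, uniformly in $x''$. By admissibility, $D^{-1/2}\in L^{\sigma/2}(W|_N)$. Young's inequality shows that $\mathcal{TT}^*$ maps $L^{\sigma'}_YL^1_{x''}$ to $L^\sigma_YL^\infty_{x''}$. So $\mathcal T$ maps $L^2$ to $L^\sigma_YL^\infty_{x''}$, and Minkowski's inequality gives \eqref{str}.

Finally, $\frac q{a+1}=2+\frac\sigma{a+1}$. We bound the integrand in \eqref{rescaled} by $\prod_j|E\tilde f_j|^2R_j^{\sigma/(a+1)}$ and apply \eqref{L2}, H\"older's inequality and \eqref{str}.
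\end{proof}

\begin{proposition}\label{dom}
Let $N$ be $q$-admissible and $0<q_1<q$. If $f$ is bounded and supported in the unit ball, and $F(u)=\|f(u,\cdot)\|_2$, then
$$\|Ef\|_q^q\lesssim\int_{\|A\|\le L}\int_{\R^a}\langle F^2\rangle_g^{a+1}\langle F\rangle_g^{q-2a-2}\dd c\dd\mu_{q_1}(A).$$
\end{proposition}

\begin{proof}
For each $(x,Y)$, apply Lemma \ref{broad} with $\epsilon q=q-q_1$ to
$$h(u)=\int e\big(x\cdot\xi+\tfrac12\xi^TY\xi\big)f(u,\eta)\dd\eta.$$
Then $\int h=Ef(x,Y)$. Also $M_jh(g)$ is a sum, with summable weights, of the terms $|Ef_{j,\nu}(x,Y)|$, where $f_{j,\nu}=f\cdot(\psi_{j,\nu}\circ g^{-1})$. Since $q\ge a+1$, Jensen's inequality takes these sums outside the powers. Now integrate in $(x,Y)$ and use Lemma \ref{multi}.
\end{proof}

\subsection{An embedding theorem}
We use the following form of Guth's visibility theorem \cite{Guth}. Let $\Omega\subset\R^a$ be a finite union of unit lattice cubes, and let $M$ be a positive integer. Then there is a probability measure $\pi$ on the nonzero real polynomials of degree $O((M|\Omega|)^{1/a})$ such that, for each cube $\Box$ of $\Omega$,
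\begin{equation}\label{vis}
|\{v\in\B:V_\Box(v)\le1\}|\le\frac1M,\qquad V_\Box(v):=\int\!\int_{\{P=0\}\cap\Box}|v\cdot\mathbf n|\dd S\dd\pi(P).
\end{equation}
Here $\mathbf n$ is the unit normal and $\dd S$ is surface measure. The next lemma is derived from it by the method of \cite{Zhang}.

\begin{lemma}\label{linear}
Let $\Omega\subset\R^a$ be a finite union of dyadic cubes. There is a piecewise constant family of centered ellipsoids $C_u$, $u\in\Omega$, with $|C_u|\lesssim|\Omega|$ and the following property. Let $\|\cdot\|_u$ be the Euclidean norm with unit ball $C_u$, extended to exterior powers. Then for $1\le k\le a$ and all $c,v_1,\dots,v_k\in\R^a$,
$$\int_{\R^k}\mathbf 1_\Omega(u(t))\,\|v_1\wedge\dots\wedge v_k\|_{u(t)}\dd t\lesssim1,\qquad u(t)=c+\sum_it_iv_i.$$
\end{lemma}

\begin{proof}
If $a=1$, take $C_u=[-|\Omega|,|\Omega|]$. In general the statement is invariant under dilation, so let $\Omega$ consist of unit cubes. Apply \eqref{vis} with $M$ large. Multiply each polynomial by linear functions vanishing on the coordinate hyperplanes through the centers of the cubes, and take the square-free part. This adds at most $a|\Omega|$ to the degree, so for large $M$ the degrees are at most $\Delta\sim(M|\Omega|)^{1/a}$. Now $V_\Box(v)\ge|v|$, and the unit ball of $V_\Box$ has volume at most $1/M$. For $u\in\Box$, let $C_u$ be $\Delta$ times its John ellipsoid. Then $|C_u|\lesssim|\Omega|$ and $\Delta\|v\|_u\sim V_\Box(v)$.

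Write $V_\Box(v)=\int|v\cdot\mathbf n|\dd\nu_\Box(\mathbf n)$, and assume that the $v_i$ are independent. The convex body in $\R^k$ with support function $t\mapsto V_\Box(\sum t_iv_i)$ is comparable to an ellipsoid of volume $\sim\Delta^k\|v_1\wedge\dots\wedge v_k\|_u$. The formula for the volume of a zonoid therefore gives
$$\Delta^k\|v_1\wedge\dots\wedge v_k\|_u\sim\int|\det(v_i\cdot\mathbf n_j)|\dd\nu_\Box(\mathbf n_1)\cdots\dd\nu_\Box(\mathbf n_k).$$
It thus suffices to show, for square-free $P_1,\dots,P_k$ of degree at most $\Delta$, that
$$\int_{\R^k}\int_{P_j(z_j)=0,\ |z_j-u(t)|\le\sqrt a}|\det(v_i\cdot\mathbf n_j(z_j))|\dd S(z_1)\cdots\dd S(z_k)\dd t\lesssim\Delta^k.$$
The points where $\nabla P_j=0$ have surface measure zero and may be omitted. The integrand is the Jacobian of the map $(t,z_1,\dots,z_k)\mapsto(u(t)-z_j)_{j=1}^k$, whose image lies in a fixed bounded subset of $\R^{ak}$. A preimage of $(w_j)$ with nonzero Jacobian gives a nondegenerate solution $t$ of the $k$ equations $P_j(u(t)-w_j)=0$. By B\'ezout's theorem there are at most $\Delta^k$ of these. The area formula completes the proof.
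\end{proof}

\begin{proposition}\label{embed}
Let $\gamma\ge1$ and $r>\gamma+a-1$. Suppose that a measure $\mu$ on $GL_a(\R)$ satisfies $\mu\{A:A\B\subset C\}\lesssim|C|^{\gamma-1}$ for all centered ellipsoids $C$. Then for every bounded measurable $\Omega\subset\R^a$,
$$\iint\langle\mathbf 1_\Omega\rangle_g^r\dd c\dd\mu(A)\lesssim|\Omega|^\gamma.$$
\end{proposition}

\begin{proof}
By outer regularity and monotone convergence, we may assume that Lemma \ref{linear} applies. Write $C_u=A_u\B$, and put
$$X=A_u^{-1}A,\qquad\Theta(u,A)=\det(I+XX^T)^{1/2}.$$
By the Cauchy--Binet formula,
$$\Theta(u,A)\le1+\sum_{\emptyset\ne\mathcal I\subset\{1,\dots,a\}}\Big\|\bigwedge_{i\in\mathcal I}Ae_i\Big\|_u.$$
We average each term over $g([-2,2]^a)$, integrating first in the coordinates that belong to $\mathcal I$. Lemma \ref{linear} gives $\langle\mathbf 1_\Omega\Theta\rangle_g\lesssim1$. By H\"older's inequality,
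$$\langle\mathbf 1_\Omega\rangle_g^r\le\langle\mathbf 1_\Omega\Theta\rangle_g^{r-1}\langle\mathbf 1_\Omega\Theta^{1-r}\rangle_g\lesssim\langle\mathbf 1_\Omega\Theta^{1-r}\rangle_g.$$
After integrating in $c$, it remains to prove that $\int\Theta(u,A)^{1-r}\dd\mu(A)\lesssim|\Omega|^{\gamma-1}$ for each $u\in\Omega$.

Every $G\in U(I+XX^T)^{-1/2}$ satisfies $\|G\|\le1$, $\|GX\|\le1$ and $|\det G|\sim1/\Theta$. The condition $\|GX\|\le1$ means that $A\B\subset A_uG^{-1}\B$. Hence
\begin{align*}
\int\Theta^{1-r}\dd\mu&\lesssim\int_{\|G\|\le1}|\det G|^{r-1}\mu\{A:A\B\subset A_uG^{-1}\B\}\dx G\\
&\lesssim|\Omega|^{\gamma-1}\int_{\|G\|\le1}|\det G|^{r-\gamma}\dx G,
\end{align*}
and the last integral converges by \eqref{haar}.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{s4}

By dilation and density, it suffices to consider bounded functions $f$ supported in the unit ball. We keep the notation $F(u)=\|f(u,\cdot)\|_2$, so that $\|F\|_p\lesssim\|f\|_p$ for $p\ge2$.

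\begin{proposition}\label{off}
Let $N$ be $q$-admissible, of codimension $a\ge1$. Let $2\le p\le q$ and $q/p'>2a$. Suppose that, for all centered ellipsoids $C$,
\begin{equation}\label{carleson}
\mu_q\{A:\|A\|\le L,\ A\B\subset C\}\lesssim|C|^{q/p-1}.
\end{equation}
Then \eqref{aim} holds for $(p,\tilde q)$ for every $\tilde q>q$.
\end{proposition}

\begin{proof}
Suppose first that $F\le\mathbf 1_\Omega$, and let $q<q_2<\tilde q$. Apply Proposition \ref{dom} with the exponents $q<q_2$. Then apply Proposition \ref{embed} with $\gamma=q/p$ and $r=q_2-a-1$. This is allowed because $q/p'>2a$. We get $\|Ef\|_{q_2}^{q_2}\lesssim|\Omega|^{q/p}$. Also $\|Ef\|_\infty\lesssim|\Omega|$, so
$$\|Ef\|_{\tilde q}^{\tilde q}\lesssim|\Omega|^{q/p+\tilde q-q_2}.$$
For $q_2$ close to $q$, this reads $\|Ef\|_{\tilde q}\lesssim|\Omega|^{1/p+\delta}$ with $\delta>0$.

Now let $\|f\|_p=1$. Decompose $f$ according to the sets $\{0<F\le1\}$ and $\{2^{l-1}<F\le2^l\}$, $l\ge1$. They have measures $O(1)$ and $O(2^{-lp})$, so $\|Ef\|_{\tilde q}\lesssim\sum_{l\ge0}2^{-lp\delta}\lesssim1$.
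\end{proof}

\begin{theorem}\label{struct}
Let $N$ be a subspace of codimension $a$, let $1<p\le\infty$, and put $q_*=\min\{q,2q/p'\}$.

\noindent{\rm(1)} If $N$ is $q$-admissible and $q>q_\Q$, then \eqref{aim} holds with $p=q$.

\noindent{\rm(2)} If $N$ is $q_*$-admissible, $q/p'>2a$ and \eqref{test} holds, then \eqref{aim} holds for $(p,\tilde q)$ for every $\tilde q>q$.
\end{theorem}

\begin{proof}
Suppose that $a=0$. If $N$ is $q$-admissible, Plancherel's theorem in $x$ and the bound for $\mathcal T$ in the proof of Lemma \ref{multi} give $\|Ef\|_q\lesssim\|f\|_2$. This proves (1). Used at $q_*$, it also proves (2), by interpolation with the $L^1\to L^\infty$ estimate when $p<2$. So let $a\ge1$.

Since $D(\lambda Y)\sim_\lambda D(Y)$ for $\lambda>0$, condition \eqref{test} extends to matrices of any bounded norm. By \eqref{const},
\begin{equation}\label{sub}
\int_{W_N}D(\tilde A^TZ\tilde A)^{1-q/2}\dd Z\lesssim\int_WD(\tilde A^TY\tilde A)^{1-q/2}\dd Y\qquad(\|A\|\lesssim1).
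\end{equation}

(1) Choose $q_1$ with $\max\{q_\Q,2a+2\}<q_1<q$. Lemma \ref{compare} and \eqref{sub}, used at $q_1$, give $\mu_{q_1}\{\|A\|\le L\}<\infty$. The integrand in Proposition \ref{dom} is at most $\langle F^q\rangle_g$, whose integral in $c$ is $\|F\|_q^q$. This proves (1).

(2) If $p\ge q$, then \eqref{test} with $A=I$ gives $q>q_\Q$. The claim follows from (1) and the trivial $L^\infty$ bound.

If $2\le p<q$, then Lemma \ref{compare}, \eqref{sub} and \eqref{test} give
$$\mu_q\{A:A\B\subset A_0\B\}\lesssim|\det A_0|^{q-1-q/p'}=|\det A_0|^{q/p-1}\qquad(\|A_0\|\lesssim1).$$
For any centered ellipsoid $C$, John's theorem puts $C\cap L\B$ inside such an ellipsoid $A_0\B$ of volume $O(|C|)$. So \eqref{carleson} holds, and Proposition \ref{off} applies.

If $p<2$, then $q_*=2q/p'$. Since $D(\tilde A^TZ\tilde A)\lesssim1$ on $\PP(A)$, \eqref{sub} and \eqref{test} give $|\PP(A)|\lesssim|\det A|^{1-q_*/2}$ for $\|A\|\le L$. Hence $\dd\mu_{q_*}\lesssim|\det A|^{q_*/2-1}\dx A$ there. By \eqref{haar} and invariance, \eqref{carleson} holds for the pair $(2,q_*)$. As $q_*/2>2a$, Proposition \ref{off} gives \eqref{aim} for $(2,\tilde q_*)$ whenever $\tilde q_*>q_*$. Interpolation with the $L^1\to L^\infty$ estimate finishes the proof.
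\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The necessity in (1) was shown after Lemma \ref{bump}. The sufficiency in (1) and part (2) follow from Theorem \ref{struct} and Lemma \ref{choice}. For (2) we use that lemma at $q_*$, and note that $2a<q_*/2\le q/p'$.

For (3), assume \eqref{test}. Taking $A=I$ gives $q>q_\Q$. Next let $N$ be any subspace of codimension $a\ge1$, and let $A$ be the identity on $N$ and multiplication by $\delta$ on $N^\perp$. The set of $Y\in W$ with $\|A^TYA\|\le1$ has measure $\gtrsim\delta^{-\dim W_N}$. Letting $\delta\to0$ in \eqref{test}, we obtain
\begin{equation}\label{knapp}
q/p'\ge1+\tau(W).
\end{equation}
By \eqref{tau}, this gives $2q/p'\ge q_\Q$. So $\min\{q,2q/p'\}>2+5\sqrt n$, and (2) applies.
\end{proof}

\section{Final remarks and more applications}\label{s5}

When all the forms vanish on a subspace of codimension $a$, Theorem \ref{struct} proves the first conjecture of Gan--Guth--Oh for $q>2a+2$, whatever $n$ is. Here are three cases in which the range can be written down. The first is the open example of \cite[Section 5]{CMP}. The second gives critical exponents that are not integers. In the third, the corner of the range is off the diagonal $p=q$, so Proposition \ref{embed} is needed.

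\begin{theorem}
In each of the following cases \eqref{aim} holds in the stated range, which is sharp up to its boundary.

\noindent{\rm(1)} Let $n\ge4$ and $\Q=(\xi_1^2,\xi_1\xi_2,\dots,\xi_1\xi_{n-1},\xi_1\xi_n+\xi_2^2)$. The range is
$$q>n+2,\qquad\frac1p+\frac{n+1}q<1.$$

\noindent{\rm(2)} Let $n\ge2a^2$ and $y\cdot\Q(u,\eta)=u^TM(y)\eta$, where $M(y)$ has $a$ rows and has rank $a$ for all $y\ne0$. An example is $Q_l=\sum_{i=1}^au_i\eta_{i+l-1}$, $1\le l\le n$. The range is
$$q>2+\frac na,\qquad\frac1p+\frac{1+n/a}q<1.$$

\noindent{\rm(3)} Let $b\ge4$ and $(u,\eta)\in\R^2\times\R^b$. Let $\Q$ consist of $u_1\eta_1+u_2\eta_2$ and the other $2b-2$ products $u_i\eta_j$. The range is
$$q>b+2,\qquad\frac1p+\frac{b+1/2}q<1.$$
\end{theorem}

\begin{proof}
(1) Take $N=\{\xi_1=\xi_2=0\}$, so that $W|_N=0$ and $a=2$. Put $v=(y_3,\dots,y_n)$ and $m=|1+2iy_n|$. By \eqref{schur},
$$D=\big|(1+|v|^2+2iy_1)(1+2iy_n)+y_2^2\big|=m\,\big|1+|v|^2+y_2^2/m^2+i(2y_1+t)\big|,$$
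where $t$ is real and independent of $y_1$. Integrating $D^{-s}$ in $y_1$ and $y_2$ gives a multiple of $m^{1-s}(1+|v|^2)^{3/2-s}$, provided that $s>3/2$. The integral in $y_3,\dots,y_{n-1}$ converges exactly when $2s>n$, and is then comparable to $m^{n+1-3s}$. The integral in $y_n$ converges exactly when $3s>n+2$. For $n\ge4$ this gives $q_\Q=n+2\ge2a+2$.

Theorem \ref{struct}(1), interpolation with the $L^1\to L^\infty$ estimate and H\"older's inequality give the stated range. Taking $A=\operatorname{diag}(\delta,1,\dots,1)$ in \eqref{test} shows that $q/p'\ge n+1$ is necessary.

(2) Take $N=\{u=0\}$. By \eqref{schur}, $D\sim(1+|y|)^{2a}$, so $q_\Q=2+n/a\ge2a+2$. We argue as in (1), and use \eqref{knapp} for the necessity.

(3) Take $N=\{u=0\}$. The matrices $Z_2$ form the hyperplane of $2\times b$ matrices whose $(1,1)$ and $(2,2)$ entries agree. For every unit vector $\omega\in\R^2$, the map $Z_2\mapsto\omega^TZ_2$ is onto $\R^b$, with a kernel of dimension $b-1$. If $A$ has singular values $\alpha\ge\beta$, it follows that
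$$|\PP(A)|\lesssim\alpha^{-b}\beta^{1-b}=|\det A|^{1-b}\|A\|^{-1}.$$
Let $A=A_0G$, and let $\omega_0$ be a unit vector with $|A_0\omega_0|=\|A_0\|$. Then $\|A\|\ge\|A_0\||G^T\omega_0|\ge|\det A_0|^{1/2}|G^T\omega_0|$. Hence
$$\mu_q\{A:A\B\subset A_0\B\}\lesssim|\det A_0|^{q-b-3/2}\int_{\|G\|\le1}\frac{|\det G|^{q-b-1}}{|G^T\omega_0|}\dx G.$$
After a rotation, $G^T\omega_0$ is the first row $w$ of $G$. If $t$ is the component of the second row perpendicular to $w$, the integrand is $|w|^{q-b-4}|t|^{q-b-3}$ with respect to Lebesgue measure. So the integral converges for $q>b+2$.

Thus \eqref{carleson} holds when $2\le p\le q$, $q>b+2$ and $q/p'\ge b+\frac12$. Since $b\ge4$, Proposition \ref{off} applies. Interpolation and H\"older's inequality give the other values of $p$.

The condition $q/p'\ge b+\frac12$ is necessary by \eqref{knapp}. The matrices $Z_2$ of rank one form a cone of dimension $b$, and $D\sim1+\|Z\|^2$ on its unit neighborhood. So $q>b+2$ is necessary as well.
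\end{proof}

\begin{remark}
For $n=3$, the computation in (1) gives $q_\Q=16/3$. The range $q>n+2$ suggested in \cite{CMP} is therefore false in that case.
\end{remark}

Finally, we indicate what remains open. The loss of $\epsilon$ in Lemma \ref{broad} keeps us from the boundary of the range when $p<q$. Theorem \ref{main} also does not contain the main theorem of \cite{CMP}, which allows the critical exponent to stay bounded as $n$ grows. The order $\sqrt n$ is the limit of the present argument. If $W$ consists of all quadratic forms in $d$ variables, then $n=d(d+1)/2$, and no subspace is $q$-admissible unless $q>2d+2$.

\end{document}
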